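\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newcommand\RR{{\mathbb R}}
\newcommand\TT{{\mathbb T}}
\newcommand\Sp{{\mathbb S}}
\newcommand\cE{{\mathcal E}}
\newcommand\cH{{\mathcal H}}
\newcommand\cK{{\mathcal K}}
\newcommand\cN{{\mathcal N}}
\newcommand\cO{{\mathcal O}}
\newcommand\cR{{\mathcal R}}
\newcommand\cT{{\mathcal T}}
\newcommand\ve{\varepsilon}
\newcommand\vv{\langle v\rangle}
\newcommand\one{{\mathbf 1}}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{rema}[theo]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Compressible Euler limit for weak solutions]
{The Boltzmann equation without angular cutoff: compressible Euler limit for large weak solutions with Pauli exclusion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The full compressible Euler system in three dimensions is derived from global weak solutions of the Boltzmann equation for fermions. The limit holds for as long as the Euler flow is $C^1$, provided only that the initial relative entropy tends to zero. No control of large velocities, no local conservation of energy and no smallness of the flow is assumed. Hard spheres and all inverse power laws without angular cutoff are covered. For classical particles the same limit is obtained conditionally, for solutions that satisfy local balance laws and a weak bound in some $L^q$, $q>1$.
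\end{abstract}

\maketitle

\section{Introduction}

The global classical solutions of the non-cutoff Boltzmann equation obtained in \cite{amuxy,gs} stay close to a single equilibrium. For general data in three space dimensions, only weak solutions are known to exist for all time \cite{dl,av,lions}. A basic question is whether such solutions reproduce gas dynamics when the mean free path is small. Consider
\begin{equation}\label{eq}
f_t+v\cdot\nabla_xf=\frac1\ve\,Q_\delta(f),\qquad f|_{t=0}=f_0,\qquad x\in\TT^3,\ v\in\RR^3,
\end{equation}
where $0<\ve\le1$ is the Knudsen number, $0\le\delta\le1$, $f\ge0$, $\delta f\le1$, and
\begin{gather*}
Q_\delta(f)=\int_{\RR^3}\int_{\Sp^2}B\,(F'-F)\,d\sigma dv_*,\\
F=ff_*(1-\delta f')(1-\delta f'_*),\qquad F'=f'f'_*(1-\delta f)(1-\delta f_*).
\end{gather*}
Stars and primes indicate evaluation at $v_*$ and at
\[
v'=\frac{v+v_*}2+\frac{|z|}2\sigma,\qquad v'_*=\frac{v+v_*}2-\frac{|z|}2\sigma,\qquad z=v-v_*.
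\]
For $\delta=0$ this is Boltzmann's equation. For $\delta>0$ it is the Uehling--Uhlenbeck equation for fermions, in which $\delta$ measures the Pauli exclusion.

The cross-section $B=B(|z|,\cos\theta)\ge0$, with $\cos\theta=\sigma\cdot z/|z|$, is supported in $\theta\le\pi/2$. We suppose that
\begin{equation}\label{low}
B\ge b_0\min\{|z|,|z|^{-1}\}^k\qquad\text{for }\theta\in I,
\end{equation}
for some $b_0>0$, $k\ge4$ and some open interval $\emptyset\ne I\subset(0,\pi/2)$. To construct solutions we also suppose that
\begin{equation}\label{up}
B\le b_1|z|^\gamma\theta^{-2-2s},\qquad 0<s<1,\quad -3<\gamma<2-2s .
\end{equation}
Both conditions hold for hard spheres, and for all inverse power laws ($\gamma=1-4s$) with or without angular cutoff.

The local equilibrium with parameters $U=(\alpha,u,T)\in\RR\times\RR^3\times(0,\infty)$ is
\[
M=\frac1{\delta+e^{-\ell}},\qquad \ell=\alpha-\frac{|v-u|^2}{2T}.
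\]
Its density and pressure are $\rho=\int M\,dv$ and $p=\frac13\int|v-u|^2M\,dv$. By an \emph{Euler flow} we mean a function $U\in C^1([0,t_*]\times\TT^3)$, with $T>0$, such that
\begin{equation}\label{euler}
D_t\rho+\rho\,{\rm div}\,u=0,\qquad \rho D_tu+\nabla p=0,\qquad D_tp+\tfrac53\,p\,{\rm div}\,u=0,
\end{equation}
where $D_t=\partial_t+u\cdot\nabla_x$. For every $\delta$ this is the usual Euler system of a monatomic gas.

The entropy density and the entropy dissipation are
\[
\eta(f)=f\log f+\frac{1-\delta f}{\delta}\log(1-\delta f),\qquad
D(f)=\frac14\iiint B\,(F'-F)\log\frac{F'}F\,d\sigma dv_*dv,
\]
with $\eta(f)=f\log f-f$ when $\delta=0$. Note that $\eta'(M)=\ell$. The relative entropy is
\[
h(f|M)=\eta(f)-\eta(M)-\ell\,(f-M)\ge0,\qquad \cH(t)=\iint h(f|M)(t)\,dvdx.
\]
Our main result is the following. Weak solutions are defined in \eqref{weak} below.

\begin{theo}\label{main}
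Assume \eqref{low} and \eqref{up}. Let $0<\delta\le1$, $0<\ve\le1$, and let $f_0$ satisfy $0\le\delta f_0\le1$ and $(1+|v|^2)f_0\in L^1(\TT^3\times\RR^3)$. Then \eqref{eq} has a global weak solution $f$ such that, for every Euler flow on an interval $[0,t_*]$,
\begin{equation}\label{est}
\sup_{0\le t\le t_*}\cH(t)\le \exp\Big(C\big(1+\sqrt{\log(1/\delta)}\,\big)\Big)\,\big(\cH(0)+\ve\big).
\end{equation}
The constant $C$ depends only on $b_0,k,I,t_*$, $\|U\|_{C^1}$ and $\min T$.
\end{theo}

We shall see in \eqref{L1} that
\[
\iint(1+|v|^2)|f-M|\,dvdx\le C(\cH+\cH^{1/2}).
\]
So, if $\delta$ is fixed and $\cH(0)\to0$ as $\ve\to0$, the mass, momentum and energy densities of $f$ converge to those of the Euler flow in $L^\infty(0,t_*;L^1(\TT^3))$. The rate is $\ve^{1/2}$ when $\cH(0)=O(\ve)$. The estimate also allows $\delta\to0$: if $\cH(0)\le\ve^a$ with $a>0$, it is enough that $\log(1/\delta)=o(|\log\ve|^2)$, and the limit is then a classical Maxwellian.

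Theorem \ref{main} comes from an estimate that includes the classical equation. Write $\cT=\partial_t+v\cdot\nabla_x$ and $\vv=(1+|v|^2)^{1/2}$. We call a solution \emph{admissible} on $[0,t_*]$ if $\vv^2f+|\eta(f)|$ is bounded in $L^1(\TT^3\times\RR^3)$, if $v\,\eta(f)$ is integrable in $(t,x,v)$, and if for all $t\le t_*$ and all $C^1$ functions $\chi(t,x)\in\RR$, $\xi(t,x)\in\RR^3$,
\begin{gather}
\Big[\iint f\,(\chi+\xi\cdot v)\Big]_0^t=\int_0^t\!\!\iint f\,\cT(\chi+\xi\cdot v),
\qquad \Big[\iint|v|^2f\Big]_0^t\le0,\label{A1}\\
\Big[\iint\chi\,\eta(f)\Big]_0^t+\frac1\ve\int_0^t\!\!\int\chi\,D(f)\le\int_0^t\!\!\iint\eta(f)\,\cT\chi\qquad\text{when }\chi\ge0.\label{A2}
\end{gather}
These are the local balances of mass, momentum and entropy, and the \emph{global} energy inequality. They hold for smooth rapidly decaying solutions for which $\eta'(f)$ has polynomial growth.

\begin{theo}\label{general}
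Assume \eqref{low} and let $0\le\delta\le1$, $0<\ve\le1$. For every admissible solution, every Euler flow on $[0,t_*]$ and every $W\ge1$,
\[
\sup_{0\le t\le t_*}\cH(t)+\frac1\ve\int_0^{t_*}\!\!\int D(f)
\le e^{CW}\Big(\cH(0)+\ve+\int_0^{t_*}\!\!\iint_{\{f>e^{W^2}\}}|v|\,f\log f\Big),
\]
where $C$ depends on the same quantities as in Theorem \ref{main}.
\end{theo}

\begin{coro}\label{class}
Assume \eqref{low}, let $\delta=0$, and fix an Euler flow. Let $f_\ve$ be admissible solutions with $e_\ve=\cH(0)+\ve\to0$. If, for some $q>1$,
\[
\log\Big(2+\int_0^{t_*}\!\!\iint f_\ve^q\Big)=o\big(|\log e_\ve|^2\big),
\]
then $\sup_{t\le t_*}\cH(t)\le e_\ve^{1-o(1)}$. This applies when $f_\ve$ is bounded in $L^q$. It also applies when $\cH(0)\le\ve^a$ and $\|f_\ve\|_{L^q}\le\ve^{-N}$ for some $a,N>0$.
\end{coro}

\begin{rema}
The compressible Euler limit was established for analytic data in \cite{nishida}, and for strong solutions near a Hilbert expansion in \cite{caflisch,gjj}; see \cite{jz} for fermions. For weak solutions the incompressible limits are known \cite{lm,sr,gsr}, but the compressible results have been conditional \cite{bgl,zak}. Two obstacles are well known \cite[Chapter 6]{srbook}. Weak solutions are not known to conserve energy locally, and the energy flux is cubic in $v$, so that the relative entropy does not control it. The second obstacle also appears for particle systems \cite{ovy}. For relative entropy arguments in BGK models see \cite{bv,alves}. To our knowledge, Theorem \ref{main} is the first unconditional derivation of the full Euler system from large weak solutions of a non-relativistic Boltzmann equation in three space dimensions.

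We use the relative entropy method \cite{yau}, but multiply the relative entropy density by the temperature of the Euler flow. The coefficient of $|v|^2f$ then becomes constant, and the energy flux never appears. In continuum mechanics this weight is due to Dafermos \cite{daf}, and it was used for weak-strong uniqueness in \cite{fn,bf}. At the kinetic level it leaves the entropy flux to be estimated, together with the stress. This is done in Proposition \ref{flux}, by means of a nonlinear coercivity estimate that is uniform in $\delta$.
\end{rema}

\begin{rema}
We do not settle the case $\delta=0$ for the solutions of \cite{dl,av}. They are not known to be admissible, and no $L^q$ bound is available for them. Theorem \ref{general} shows that, for admissible solutions, the only possible obstruction is the entropy flux carried by very large values of $f$. Slow decay in $v$ is not an obstruction.
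\end{rema}

Section 2 contains the coercivity and flux estimates, in which $t$ and $x$ are parameters. Theorem \ref{general} and Corollary \ref{class} are proved in Section 3, and Theorem \ref{main} in Section 4.

\section{Functional estimates of collision operators}

In this section $f=f(v)$, and $U$ ranges over a compact subset $\cK$ of $\RR\times\RR^3\times(0,\infty)$. The constants in $\lesssim$ and $\sim$ depend only on $\cK,b_0,k,I$. In particular they are uniform in $\delta\in[0,1]$. We put
\[
w=v-u,\qquad H=\int h(f|M)\,dv .
\]

\subsection{Equilibria and relative entropy}
Since $1-\delta M=(1+\delta e^\ell)^{-1}$, we have
\begin{equation}\label{gauss}
1-\delta M\sim1,\qquad M\sim e^{-|w|^2/(2T)},\qquad M\le e^\ell .
\end{equation}
Let $P(\alpha)$ be the pressure at $T=1$. With $m=M(1-\delta M)$, we have $\partial_\alpha M=m$, $\nabla_vM=-wm/T$ and $\nabla_v(\ell M-\eta(M))=-wM/T$. Scaling and integration by parts give
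\begin{equation}\label{thermo}
p=T^{5/2}P,\quad \rho=T^{3/2}P',\quad \int\big(\ell M-\eta(M)\big)dv=\frac pT,\quad \int\eta(M)\,dv=\rho(\alpha-\kappa),
\end{equation}
where
\[
\kappa=\frac{5p}{2\rho T}=\frac{5P(\alpha)}{2P'(\alpha)} .
\]
At $T=1$ the integrals of $m$, $|w|^2m$, $|w|^4m$ are $P''$, $3P'$, $15P$. The Cauchy--Schwarz inequality gives $3P'^2<5PP''$. Hence $\rho^5/p^3=P'^5/P^3$ is a function of $\alpha$ with positive derivative.

Let $\lambda(a,b)=a\log(a/b)-a+b$. Then
\begin{gather*}
h(f|M)=\lambda(f,M)+\delta^{-1}\lambda(1-\delta f,1-\delta M),\\
(\sqrt a-\sqrt b)^2\le\lambda(a,b)\lesssim\big(1+\log^+(a/b)\big)(\sqrt a-\sqrt b)^2 .
\end{gather*}
Here and below, terms with the factor $\delta^{-1}$ are omitted when $\delta=0$. Define the pointwise distance $d$ by
\[
d(f,M)^2=(\sqrt f-\sqrt M)^2+\delta^{-1}\big(\sqrt{1-\delta f}-\sqrt{1-\delta M}\big)^2 .
\]
By \eqref{gauss},
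\begin{equation}\label{hd}
d(f,M)^2\le h(f|M)\lesssim\big(\vv^2+\log^+f\big)\,d(f,M)^2 .
\end{equation}

\begin{lemm}\label{point}
There is $K\ge1$ such that, with $G=Ke^{-|w|^2/(4T)}$, we have $M\le G$ and
\begin{equation}\label{big}
(\vv^2+\log^+f)\,f\lesssim h(f|M)\qquad\text{where }f\ge G .
\end{equation}
Moreover, for $W\ge1$ and $X_W=|v|\,f\log f\;\one_{\{f>e^{W^2}\}}$,
\begin{equation}\label{star}
\vv^2f+\vv|\eta(f)|\lesssim W\,h(f|M)+X_W+e^{-|v|/4}\,\one_{\{f<K\}} .
\end{equation}
\end{lemm}

\begin{proof}
Where $f\ge G$, the quantity $\log(f/M)$ is at least $\log K-\alpha+|w|^2/(4T)$, and also at least $\log f-\alpha$. For $K$ large, this gives $\log(f/M)-1\gtrsim\vv^2+\log^+f$. Now \eqref{big} follows from $h\ge\lambda(f,M)$.

Next, $|\eta(f)|\le f+f|\log f|$. Separating the cases $f\ge e^{-|v|}$ and $f<e^{-|v|}$, we find
\begin{equation}\label{neg}
f\log^-f\le|v|f+2e^{-|v|/2}\,\one_{\{f<1\}} .
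\end{equation}
It remains to estimate $\vv^2f+\vv f\log^+f$. Where $f<G$, this is $\lesssim e^{-|v|/4}$, and $f<K$. Where $f\ge G$, we use \eqref{big} together with
\[
\vv\log^+f\le W\vv\sqrt{\log^+f}\le W(\vv^2+\log^+f)\qquad\text{if }f\le e^{W^2},
\]
and $\vv f\log f\le f\log f+X_W$ otherwise.
\end{proof}

We have $|f-M|\le2\sqrt M\,d+(\sqrt f-\sqrt M)^2$. The last term is at most $f$ where $f\ge G$, and at most $\sqrt G\,d$ elsewhere. Therefore
\begin{equation}\label{L1}
\int\vv^2|f-M|\,dv\lesssim H+H^{1/2}.
\end{equation}

\subsection{Coercivity}
Let $\cN={\rm span}\{1,v_1,v_2,v_3,|v|^2\}$ and $\Delta\varphi=\varphi+\varphi_*-\varphi'-\varphi'_*$. Set
\[
\omega=\vv^{-k},\qquad \|g\|_\omega^2=\int\omega g^2dv,\qquad
B_0=\one_{\{\theta\in I\}}\frac{\min\{1,|z|\}^k}{(1+|v|^2+|v_*|^2)^{k/2}} .
\]
The kernel $B_0$ is invariant under the exchange of the two particles, and under the exchange of pre- and post-collisional velocities. If $v^1,v^2$ are any two of the four velocities in a collision, possibly the same one, then
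\begin{equation}\label{dom}
B_0\le\min\{1,|z|\}\,\omega(v^1)^{1/2}\omega(v^2)^{1/2}.
\end{equation}
By \eqref{low} and the inequality $(a-b)\log(a/b)\ge4(\sqrt a-\sqrt b)^2$,
\begin{equation}\label{Dlow}
D(f)\ge\iiint B\,(\sqrt{F'}-\sqrt F)^2\gtrsim\iiint B_0\,(\sqrt{F'}-\sqrt F)^2 .
\end{equation}

\begin{prop}\label{lin}
For $\varphi\in L^2(\omega M\,dv)$,
\[
\inf_{\psi\in\cN}\int\omega M(\varphi-\psi)^2dv\lesssim\iiint B_0\,MM_*\,(\Delta\varphi)^2 .
\]
\end{prop}

\begin{proof}
The change of variables $v\mapsto u+\sqrt T\,v$ alters $\omega$ and $B_0$ by bounded factors. By \eqref{gauss} we may thus replace $M$ by $\mu=e^{-|v|^2/2}$. The right-hand side becomes
\[
4\int\nu\mu\varphi^2+4\iiint B_0\,\mu\mu_*\,\varphi\,(\varphi_*-\varphi'-\varphi'_*),
\qquad \nu=\iint B_0\,\mu_*\,d\sigma dv_*\sim\omega .
\]
In the variable $g=(\omega\mu)^{1/2}\varphi\in L^2$, the three cross terms are given by integral operators with nonnegative kernels. By \eqref{dom}, these kernels are dominated by the corresponding kernels of the linearized hard sphere operator, which are compact on $L^2$ \cite[Chapter 7]{cip}. A positive operator on $L^2$ dominated by a compact one is compact \cite{df}. So our nonnegative form is a compact perturbation of a coercive one, and it is coercive modulo its null space.

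Suppose that $\varphi$ is in the null space. For almost every value of $(v+v_*,|z|)$, regard $\varphi+\varphi_*$ as a function of $z/|z|\in\Sp^2$. It takes equal values at almost every pair of points whose angle lies in $I$, so it is constant. Thus $\varphi$ is a collision invariant, that is, $\varphi\in\cN$ \cite[Chapter 3]{cip}.
\end{proof}

The next estimate is nonlinear, and needs no pointwise information on $f$ beyond $0\le\delta f\le1$. The use of square roots is suggested by \cite{gsr}.

\begin{prop}\label{coer}
There is $H_0>0$ with the following property. If $H\le H_0$, then there is an equilibrium $\bar M$, with parameters $\bar U$, such that
\[
|\bar U-U|\lesssim H^{1/2},\qquad \|d(f,\bar M)\|_\omega^2\lesssim D(f).
\]
\end{prop}

\begin{proof}
(a) Choice of $\bar M$. Let $\bar U$ range over a closed ball of small fixed radius centered at $U$. On this ball,
\[
|\bar U-U|\lesssim\|d(\bar M,M)\|_\omega\le\|d(\bar M,M)\|_{L^2}\lesssim|\bar U-U| .
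\]
The first inequality holds because $d(\bar M,M)\gtrsim|\bar\ell-\ell|$ for $|v|\le1$. The last one follows by differentiating with respect to the parameters.

Choose $\bar U$ minimizing $\|d(f,\bar M)\|_\omega$, and write $d=d(f,\bar M)$. By \eqref{hd} and the triangle inequality, $\|d(\bar M,M)\|_\omega\le2H^{1/2}$. Hence
\begin{equation}\label{small}
|\bar U-U|+\|d\|_{L^2}\lesssim H^{1/2},
\end{equation}
and $\bar U$ is an interior point if $H_0$ is small. Put
\[
a=\sqrt f,\quad e=\sqrt{1-\delta f},\quad \bar a=\sqrt{\bar M},\quad \bar e=\sqrt{1-\delta\bar M},
\quad \bar m=\bar a^2\bar e^2,\quad r=a\bar e-\bar ae .
\]
The derivative of $d^2$ with respect to $\bar\ell$ is $-\bar m^{1/2}r$. The variations of $\bar\ell$ fill $\cN$, so minimality gives
\begin{equation}\label{orth}
\int\omega\,\bar m^{1/2}\,r\,\psi\,dv=0\qquad\text{for all }\psi\in\cN .
\end{equation}
If $\delta=0$, then $|r|=d$. If $\delta>0$, then $(\sqrt\delta a,e)$ and $(\sqrt\delta\bar a,\bar e)$ are unit vectors making an angle $\beta\le\pi/2$, and $\delta r^2=\sin^2\beta$, $\delta d^2=2-2\cos\beta$. In both cases,
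\begin{equation}\label{rd}
r^2\le d^2\le2r^2,\qquad \delta d^2\le2,\qquad |a-\bar a|\le d,\qquad |e-\bar e|\le\sqrt\delta\,d .
\end{equation}

(b) Expansion of the dissipation. We have $\sqrt F=aa_*e'e'_*$ and $\sqrt{F'}=a'a'_*ee_*$. Since $\bar\ell\in\cN$, these two products take the same value at $f=\bar M$. Call it $\Gamma^{1/2}$, so that $\Gamma\sim\bar M\bar M_*$. Expanding each product in $a-\bar a$ and $e-\bar e$, we obtain
\[
\sqrt F-\sqrt{F'}=\Gamma^{1/2}\Delta\varphi+\cR-\cR',\qquad
\varphi=\frac a{\bar a}-\frac e{\bar e}=\frac r{\bar m^{1/2}} .
\]
Here $\cR'$ is $\cR$ with pre- and post-collisional velocities exchanged. By \eqref{rd} and $e,\bar e\le1$,
\[
|\cR|\le d\,d_*+\sqrt\delta\,(d\,\bar a_*+\bar a\,d_*)(d'+d'_*)+\delta\,\bar a\bar a_*\,d'd'_* .
\]
Each term of $\cR$ contains $d$ at two \emph{different} velocities, and this is what makes it small. By \eqref{dom} and the symmetries of $B_0$, the first and last terms contribute at most $C\|d\|_\omega^2\|d\|_{L^2}^2$ to $\iiint B_0\cR^2$.

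For the middle terms we use Carleman's formula
\[
\iint|z|\,g(v_*)\,\chi(v')\,d\sigma dv_*=4\int\frac{\chi(v')}{|v-v'|}\Big(\int_{v'+(v-v')^\perp}g\Big)dv' .
\]
The integrals of $\bar M$ over planes are bounded, and $0\le\delta d^2\le2$. Therefore
\[
\iiint B_0\,d^2\,\bar M_*\,\delta d'^2\lesssim\|d\|_\omega^2\,\sup_v\int\frac{\delta\, d(v')^2}{|v-v'|}\,dv'
\lesssim\|d\|_\omega^2\,\|d\|_{L^2}^{4/3}.
\]
The other three middle terms are estimated in the same way, after changing $\sigma$ to $-\sigma$ or exchanging the particles. With \eqref{small}, this gives
\[
\|\cR-\cR'\|_{L^2(B_0)}\lesssim H^{1/3}\|d\|_\omega .
\]

(c) Conclusion. By \eqref{orth}, $\varphi$ is orthogonal to $\cN$ in $L^2(\omega\bar m\,dv)$. Since $\bar m\sim\bar M$, Proposition \ref{lin}, applied on a compact neighborhood of $\cK$, gives
\[
\|\Gamma^{1/2}\Delta\varphi\|_{L^2(B_0)}\gtrsim\|r\|_\omega\gtrsim\|d\|_\omega .
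\]
If $H_0$ is small, the remainder is at most half of this term, and \eqref{Dlow} finishes the proof.
\end{proof}

\subsection{Stress and entropy flux}
With $A(w)=w\otimes w-\frac13|w|^2{\rm Id}$, define
\[
\Pi(f)=\int A(w)f\,dv,\qquad J(f)=\int w\,\big(\eta(f)+(\kappa-\alpha)f\big)\,dv .
\]
In these formulas $w,\kappa,\alpha$ always refer to $U$.

\begin{prop}\label{flux}
For all $W,R\ge1$,
\begin{align}
|\Pi(f)|+|J(f)|&\lesssim WH+\int X_W\,dv+1,\label{crude}\\
|\Pi(f)|+|J(f)|&\lesssim WH+\int X_W\,dv+D(f)^{1/2}+R^{k+3}D(f)+e^{-R/5}.\label{fine}
\end{align}
\end{prop}

\begin{proof}
Integrating \eqref{star} gives \eqref{crude}, and hence \eqref{fine} when $H>H_0$. Suppose that $H\le H_0$. Take $\bar M$ from Proposition \ref{coer} and write $d=d(f,\bar M)$. By \eqref{thermo} and the symmetry of $\bar M$ about $\bar u$,
\[
\Pi(\bar M)=\bar\rho\,A(\bar u-u),\qquad
J(\bar M)=\bar\rho\,(\bar u-u)\big((\bar\alpha-\bar\kappa)-(\alpha-\kappa)\big).
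\]
Both quantities are $O(|\bar U-U|^2)=O(H)$. It remains to bound the integral of
\[
Y=\vv^2|f-\bar M|+\vv\,|\eta(f)-\eta(\bar M)| .
\]
We split $\RR^3$ into three sets.

On $\{f\ge K\}$ we use \eqref{star} for $f$. The terms containing $\bar M$ are bounded by a constant, and hence by $C\,h(f|M)$ in view of \eqref{big}. So $Y\lesssim Wh(f|M)+X_W$.

On $\{f<K,\ |v|>R\}$ we use \eqref{star} and the decay of $\bar M$. The integral of $Y$ over this set is $\lesssim WH+\int X_W\,dv+e^{-R/5}$.

On $\{f<K,\ |v|\le R\}$ we write $\eta(f)-\eta(\bar M)=\bar\ell\,(f-\bar M)+h(f|\bar M)$. By \eqref{hd} and $|f-\bar M|\le2\bar M^{1/2}d+d^2$,
\[
Y\lesssim\vv^3\big(\bar M^{1/2}d+d^2\big).
\]
The integral over this set is $\lesssim\|d\|_\omega+R^{k+3}\|d\|_\omega^2$, and Proposition \ref{coer} gives \eqref{fine}.
\end{proof}

\section{Relative energy estimate}

Let $U$ be an Euler flow. By \eqref{euler}, $D_t(\rho^5/p^3)=0$, and hence $D_t\alpha=0$. By \eqref{thermo}, $\nabla p=\rho T\nabla\alpha+\rho\kappa\nabla T$. The Euler system therefore reads
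\begin{equation}\label{euler2}
D_t\alpha=0,\qquad D_tu=-T\nabla\alpha-\kappa\nabla T,\qquad D_tT=-\tfrac23\,T\,{\rm div}\,u .
\end{equation}
Define the relative energy
\[
\cE(t)=\int T\,H\,dx=\iint T\,h(f|M)\,dvdx\ \sim\ \cH(t).
\]

\begin{prop}\label{energy}
Every admissible solution satisfies, for $0\le t\le t_*$,
\[
\cE(t)+\frac1\ve\int_0^t\!\!\int T\,D(f)\le\cE(0)+\int_0^t\!\!\int\Big(H\,D_tT-\nabla u:\Pi(f)+\nabla T\cdot J(f)\Big).
\]
\end{prop}

\begin{proof}
By \eqref{thermo},
\begin{equation}\label{Hform}
H=\int\big(\eta(f)-\ell f\big)\,dv+\frac pT ,
\qquad\text{while}\qquad
-T\ell=\frac{|v|^2}2-u\cdot v+\frac{|u|^2}2-T\alpha .
\end{equation}
The coefficient of $|v|^2$ in $T\ell$ is constant, so the global energy inequality is all that is needed for this term. Apply \eqref{A1} with $\chi=|u|^2/2-T\alpha$ and $\xi=-u$, and apply \eqref{A2} with $\chi=T$. We obtain
\begin{equation}\label{step}
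\cE(t)+\frac1\ve\int_0^t\!\!\int T\,D(f)\le\cE(0)+\int_0^t\!\!\int\Big(\partial_tp+\int\big(\eta(f)\,\cT T-f\,\cT(T\ell)\big)\,dv\Big).
\end{equation}
Now $\cT=D_t+w\cdot\nabla_x$ and $T\ell=T\alpha-|w|^2/2$. By \eqref{euler2},
\begin{align*}
\cT(T\ell)&=\alpha\,D_tT+\alpha\,w\cdot\nabla T+T\,w\cdot\nabla\alpha+w\cdot D_tu+w\otimes w:\nabla u\\
&=\alpha\,D_tT+(\alpha-\kappa)\,w\cdot\nabla T+w\otimes w:\nabla u\\
&=\ell\,D_tT+(\alpha-\kappa)\,w\cdot\nabla T+A(w):\nabla u .
\end{align*}
This has degree two in $v$, so every term in \eqref{step} is integrable. By \eqref{Hform}, the integral in $v$ on the right of \eqref{step} equals
\[
\Big(H-\frac pT\Big)D_tT-\nabla u:\Pi(f)+\nabla T\cdot J(f).
\]
Finally, \eqref{euler} and \eqref{euler2} give
\[
\partial_tp-\frac pT\,D_tT=\partial_tp+\tfrac23\,p\,{\rm div}\,u=-{\rm div}(pu),
\]
whose integral over $\TT^3$ is zero.
\end{proof}

\begin{proof}[Proof of Theorem \ref{general}]
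Taking $\chi=1$ in \eqref{A2} shows that $D(f)$ is integrable in $(t,x)$. Suppose first that $\ve\le\ve_0$, with $\ve_0$ small, and use \eqref{fine} with $R=5|\log\ve|$. For any given $C$, if $\ve_0$ is small enough,
\[
C\big(D^{1/2}+R^{k+3}D+e^{-R/5}\big)\le\frac{\min T}{2\ve}\,D+C'\ve .
\]
Proposition \ref{energy} then yields
\[
\cE(t)+\frac{\min T}{2\ve}\int_0^t\!\!\int D(f)\le\cE(0)+C\ve+C\int_0^{t_*}\!\!\iint X_W+CW\int_0^t\cE .
\]
For $\ve_0\le\ve\le1$ the same inequality follows from \eqref{crude}. Gronwall's lemma gives the theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{class}]
By \eqref{big} and \eqref{A1}, the energy of $f_\ve$ is bounded uniformly in $\ve$ and $t$. Let $\Lambda=\log(2+\iiint f_\ve^q)$. Where $f>e^{W^2}$ we have
\[
f\log^2f\le C_q\,e^{-(q-1)W^2/2}f^q .
\]
Hence, by the Cauchy--Schwarz inequality,
\[
\int_0^{t_*}\!\!\iint X_W\le C\exp\Big(\frac\Lambda2-\frac{(q-1)W^2}4\Big).
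\]
Choose $W^2=1+4(\Lambda+|\log e_\ve|)/(q-1)$. The right-hand side is then at most $Ce_\ve$, and $W=o(|\log e_\ve|)$. Theorem \ref{general} gives the result.
\end{proof}

\section{Global existence}

In this section $\delta>0$ and $\ve$ are fixed. Unless stated otherwise, constants may depend on them. A \emph{global weak solution} of \eqref{eq} is a function $f$ with $0\le\delta f\le1$, weakly continuous in $t$, with bounded mass and energy, such that
\begin{equation}\label{weak}
\iint f_0\,\phi|_{t=0}+\iiint f\,\cT\phi+\frac1{2\ve}\int B\,(F'-F)(\phi-\phi')\,d\sigma dv_*dvdxdt=0
\end{equation}
for all $\phi\in C_c^\infty([0,\infty)\times\TT^3\times\RR^3)$. The last integral is required to converge absolutely.

The construction follows known lines \cite{dol,lions,alex,lu}. We give it in full because the entropy estimate has to be applied to the approximate solutions.

\subsection{Truncated equations}
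For large $n$, put
\[
B_n=\min\{B,\ n\langle z\rangle^{-k}\},\qquad f_{0,n}=\Big(1-\frac1n\Big)f_0+\frac1{2n}e^{-|v|^2}.
\]
The kernel $B_n$ satisfies \eqref{low} with the same constants as $B$, and it is integrable on $\RR^3\times\Sp^2$. The corresponding collision operator has the form $(1-\delta f)\,L^+(f)-f\,L^-(f)$. On $\{0\le\delta f\le1\}$, the operators $L^\pm$ are nonnegative, bounded and Lipschitz in $L^\infty$. As in \cite{dol}, iteration along characteristics gives a unique global solution $f_n$ with data $f_{0,n}$. It satisfies
\[
f_n\ge\frac1{2n}e^{-C_nt-|v|^2},\qquad 1-\delta f_n\ge\frac1{2n}e^{-C_nt}.
\]
Since $\iint B_nf_*\,d\sigma dv_*\le C_n$, we also have
\[
\iiint B_n(F+F')\big(\vv^2+\langle v_*\rangle^2\big)\,d\sigma dv_*dv\le C_n\int\vv^2f\,dv .
\]
So the mass and energy of $f_n$ remain finite, and the gain and loss terms are integrable with the weight $\vv^2$.

On bounded time intervals, $|\eta'(f_n)|\le C_n\vv^2$. We may therefore multiply the equation by $1$, $v$, $|v|^2$ and $\eta'(f_n)$, and symmetrize in the usual way. This gives \eqref{A1} and \eqref{A2}, with the dissipation $D_n$ of $B_n$. By \eqref{neg} and $\delta f_n\le1$,
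\begin{equation}\label{etab}
|\eta(f_n)|\le C\vv f_n+2e^{-|v|/2},
\end{equation}
so $v\,\eta(f_n)$ is integrable. Thus $f_n$ is admissible. Taking $\chi=1$, we obtain
\begin{equation}\label{apriori}
\sup_{t\ge0}\iint\vv^2f_n+\int_0^\infty\!\!\int D_n(f_n)\le C\qquad\text{uniformly in }n .
\end{equation}

\subsection{Passage to the limit}
For $0<\tau\le1$, let $\cO_\tau$ be the set of collisions for which $\theta\le\tau$, or $|z|\le\tau$, or $|z|\ge1/\tau$. Thus $\cO_1$ contains all collisions. The first lemma uses the dissipation as in \cite{villani}.

\begin{lemm}\label{graz}
Let $0\le\delta f\le1$, and let $\phi\in C^1(\RR^3)$ be supported in $|v|\le R$. Then
\[
\iiint_{\cO_\tau}B_n|F'-F|\,|\phi-\phi'|\le c_R(\tau)\,\|\phi\|_{C^1}\,D_n(f)^{1/2}\Big(\int\vv^2f\,dv\Big)^{1/2},
\]
where $c_R$ is bounded, is independent of $n$, and tends to $0$ as $\tau\to0$.
\end{lemm}

\begin{proof}
We have
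\[
|\phi-\phi'|\le C\|\phi\|_{C^1}\min\{1,\theta|z|\}\big(\one_{\{|v|\le R\}}+\one_{\{|v'|\le R\}}\big).
\]
Use the Cauchy--Schwarz inequality, the first bound in \eqref{Dlow}, the pre-post-collisional symmetry, and $F+F'\le\delta^{-1}(f_*+f'_*)$. It is then enough to estimate
\[
\iiint_{\cO_\tau\cap\{|v|\le R\}}|z|^\gamma\theta^{-2-2s}\min\{1,\theta^2|z|^2\}\,(f_*+f'_*).
\]
In the term with $f'_*$ we change $v_*$ to $v'_*$, keeping $v$ and $\sigma$ fixed \cite{advw}. The Jacobian is $(1+\cos\theta)/8\ge1/8$. The new relative speed is $|z|\cos(\theta/2)$, and the new angle is $\theta/2$. So the whole integral is bounded by $C\int f_*\int_{|v|\le R}N_\tau(v-v_*)\,dvdv_*$, where
\[
N_\tau(z)=|z|^\gamma\int_{\Sp^2}\one_{\cO_{\min\{2\tau,1\}}}\,\theta^{-2-2s}\min\{1,\theta^2|z|^2\}\,d\sigma .
\]
We have $N_\tau\le C\min\{|z|^{\gamma+2},|z|^{\gamma+2s}\}$, and $N_\tau(z)\to0$ for $z\ne0$ as $\tau\to0$. Since $\gamma>-3$ and $\gamma+2s<2$, the function $\langle v_*\rangle^{-2}\int_{|v|\le R}N_\tau(v-v_*)\,dv$ is bounded and tends to $0$ uniformly in $v_*$.
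\end{proof}

\begin{lemm}\label{prod}
Let $g_n\rightharpoonup g$ weakly-$*$ in $L^\infty(\RR^3)$, and let $F_n,F'_n$ and $F,F'$ be formed from $g_n$ and $g$. For every bounded, compactly supported $\zeta(v,v_*,\sigma)$,
\[
\iiint\zeta\,(F_n'-F_n)\longrightarrow\iiint\zeta\,(F'-F).
\]
\end{lemm}

\begin{proof}
The quartic terms cancel, so that
\[
F'-F=g'g'_*(1-\delta g-\delta g_*)-gg_*(1-\delta g'-\delta g'_*).
\]
By the collision symmetries, it suffices to treat the products $gg_*$ and $gg_*g'$. The functions $g_n(v)g_n(v_*)$ converge weakly-$*$ on $\RR^6$. So it is enough to show that $\int\zeta\,(g_n-g)(v')\,d\sigma\to0$ in $L^1(dvdv_*)$.

Let $y=(v+v_*)/2$. By density in $L^1$, we may take $\zeta=\zeta_1(y)\zeta_2(z)\zeta_3(\sigma)$ with smooth, compactly supported factors. We may then suppose that the functions $g_n-g$ are supported in a fixed ball. For fixed $z\ne0$,
\[
y\longmapsto\int\zeta_3(\sigma)\,(g_n-g)\big(y+\tfrac12|z|\sigma\big)\,d\sigma
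\]
is the convolution of $g_n-g$ with a smooth density on a sphere. The Fourier transform of that measure vanishes at infinity, and the Fourier transform of $g_n-g$ tends to zero pointwise and boundedly. By Plancherel's theorem the convolution tends to $0$ in $L^2(dy)$. Dominated convergence in $z$ completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
(a) Compactness. By Lemma \ref{graz} with $\tau=1$ and \eqref{apriori}, the functions $t\mapsto\iint f_n\phi\,dvdx$ are equicontinuous for each $\phi\in C_c^\infty(\TT^3\times\RR^3)$. Along a subsequence, $f_n(t)\rightharpoonup f(t)$ weakly-$*$ for every $t\ge0$. The limit is weakly continuous, satisfies $0\le\delta f\le1$ and $f(0)=f_0$, and has bounded mass and energy.

The same lemma shows that, locally, $\cT f_n=\mu_n^0+{\rm div}_v\mu_n^1$ with measures $\mu_n^0,\mu_n^1$ bounded uniformly in $n$. For a sequence that is bounded in $L^\infty$ and has this property, the averages $\int f_n\psi\,dv$, $\psi\in C_c^\infty(\RR^3)$, are relatively compact in $L^1_{\rm loc}(dtdx)$ \cite{dlm,ps}. After a diagonal extraction,
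\[
f_n(t,x,\cdot)\rightharpoonup f(t,x,\cdot)\quad\text{weakly-$*$, for almost every }(t,x).
\]

(b) The equation. Fix $\phi$ as in \eqref{weak}, and fix $\tau$. Outside $\cO_\tau$, all four velocities are bounded on the support of $\phi-\phi'$, and $B_n=B$ is bounded there for large $n$. By Lemma \ref{prod} and dominated convergence in $(t,x)$, the part of the collision term outside $\cO_\tau$ converges. By Lemma \ref{graz} and \eqref{apriori}, the part inside $\cO_\tau$ is at most $Cc_R(\tau)$, uniformly in $n$.

The same convergence holds after the integrand is multiplied by the sign of $(F'-F)(\phi-\phi')$, formed with the limit $f$. Hence the integral of $B|F'-F||\phi-\phi'|$ outside $\cO_\tau$ is bounded independently of $\tau$, and the integral in \eqref{weak} converges absolutely. Letting $n\to\infty$ and then $\tau\to0$ gives \eqref{weak}. No Euler flow has been used in the choice of $f$.

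(c) The estimate. Let $U$ be any Euler flow. Apply Theorem \ref{general} to $f_n$ with
\[
W=1+\sqrt{\log(1/\delta)} .
\]
Since $f_n\le1/\delta<e^{W^2}$, the integral over $\{f_n>e^{W^2}\}$ vanishes. Thus, for $0\le t\le t_*$,
\[
\iint h\big(f_n(t)\,|\,M(t)\big)\le e^{CW}\Big(\iint h\big(f_{0,n}\,|\,M(0)\big)+\ve\Big),
\]
where $C$ is independent of $n$, $\ve$ and $\delta$. On the right, $\iint h(f_{0,n}|M(0))\to\cH(0)$ by \eqref{etab} and dominated convergence. The left-hand side is lower semicontinuous under weak-$*$ convergence, because $h$ is nonnegative and convex in $f$. Letting $n\to\infty$ proves \eqref{est}.
\end{proof}

\end{document}
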